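\documentclass[oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\TM}{\mathsf{M}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rF}{\mathrm{F}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
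\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\setlist[enumerate]{label=(\roman*)}

\title{Unobstructedness of Toric Varieties Is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no algorithm can decide, from the fan, whether a smooth complete toric variety has unobstructed deformations. To any Turing machine and any $n\geq 43$ we associate a smooth complete toric $n$-fold $X$ with $\dim H^2(X,\T_X)\leq 1$. The deformation space of $X$ is smooth if the machine runs forever, and is a reducible, non-reduced hypersurface if the machine halts. In particular, the dimension of the deformation space is not a computable function of the fan, and no computable function bounds the order at which the first obstruction appears. The proof uses a cyclically nested configuration of stars in a fan, along which a cohomology class is transported by iterating a tropical polynomial map.
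\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and motivation}
Fix an algebraically closed field $\KK$ of characteristic zero, and let $X=X_\Sigma$ be the smooth complete toric variety over $\KK$ with fan $\Sigma$. The deformation functor $\Def_X$ has a hull, which is a quotient of a power series ring in $\dim H^1(X,\T_X)$ variables. One calls $X$ \emph{unobstructed} if the hull is the whole power series ring. Since $X$ is given by finite combinatorial data, one would like to read off the hull from $\Sigma$.

Much of this program has been carried out. N.~Ilten described the tangent space and proved that smooth complete toric surfaces are unobstructed \cite{ilten}. Ilten and R.~Vollmert integrated the homogeneous first order deformations \cite{IV}. Ilten and C.~Turo computed the cup product and found the first obstructed examples \cite{IT}. They also suggested that, despite the obstructions, this deformation problem might admit a complete explicit description \cite[\S1.3]{IT}. Most recently, Ilten and S.~Robins gave a combinatorial procedure that computes the hull to any prescribed order \cite[\S5.2]{IR}. They obtained a sufficient criterion for unobstructedness, found threefolds whose first obstruction is cubic, and determined which iterated $\PP^1$-bundles of dimension three are obstructed.

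If $X$ is obstructed, the procedure of Ilten and Robins will eventually say so. If no obstruction appears, however, it is not clear when to stop. Infinitely many monomials in the deformation parameters can have the degree of a given obstruction, see \cite[\S6.4]{IR}. Thus a basic question remains: is there a finite test, necessary and sufficient, for $X_\Sigma$ to be unobstructed? We show that there is none.

\subsection{Main results}
All Turing machines are run on the empty input.

\begin{thm}[See \S\ref{sec:proofs}]\label{thm:main}
Let $n\geq 43$. There is an algorithm which, given a Turing machine $\TM$, produces the fan of a smooth complete toric variety $X$ of dimension $n$ with $\dim H^2(X,\T_X)\leq 1$ such that:
\begin{enumerate}
\item if $\TM$ does not halt, then $X$ is unobstructed;
\item if $\TM$ halts, then the hull of $\Def_X$ is a hypersurface that is both reducible and non-reduced.
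\end{enumerate}
\end{thm}

\noindent For example, Goldbach's conjecture is equivalent to the unobstructedness of a certain toric variety of dimension $43$.

\begin{cor}\label{cor:main}
Fix $n\geq 43$ and let $\Sigma$ range over the smooth complete fans in $\RR^n$.
\begin{enumerate}
\item It is undecidable whether $X_\Sigma$ is unobstructed, whether its hull is reduced, and whether its hull is irreducible.
\item The dimension of the hull is not a computable function of $\Sigma$.
\item No computable function of $\Sigma$ bounds the minimal degree of an obstruction equation for all obstructed $X_\Sigma$.
\item If ZFC is consistent, some $X_\Sigma$ is unobstructed but cannot be proved to be so in ZFC.
\end{enumerate}
\end{cor}

Non-projective varieties are essential here. For smooth \emph{projective} toric varieties, unobstructedness can be decided using the Hilbert scheme, see Remark \ref{rem:proj}. We have not tried to optimize the number $43$, and we do not know whether the problem is decidable for threefolds. We also do not classify the rings that occur as hulls, a problem raised in \cite[\S1.1]{IR}. What Theorem \ref{thm:main} shows is that no such classification can come with an algorithm that locates a given fan in it.

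\subsection{Our approach}
The first step isolates a single equation. Let $Y$ be a toric variety with a line bundle $L$ such that $H^2(Y,\T_Y)=H^2(Y,L)=0$. Let $C\subset Y$ be an invariant curve with trivial normal bundle on which $L$ has degree $-2$. From these data we build a toric variety $X$ which is unobstructed exactly when the restriction map $H^1(Y,L)\to H^1(C,L|_C)$ is zero and stays zero under all deformations of $Y$ and $C$.

The second step makes this restriction map carry out a computation. The fan of $Y$ has $21$ distinguished rays. The star of each is a thin wall surrounding a pocket, and each wall reaches into the pocket of the next one, cyclically. When $Y$ is deformed, crossing a wall changes a coordinate by a polynomial shear. On the leading terms of a class in $H^1(Y,L)$, this has the effect of a substitution of variables. Because the walls form a cycle, the substitutions are repeated indefinitely as the order of the deformation grows. The restriction of the class to the deformations of $C$ then detects whether an orbit of the tropicalized substitutions ever meets a certain hyperplane.

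The geometry requires these tropical maps to be minima of linear forms with non-negative coefficients. The remaining step is to simulate a Turing machine by maps of this restricted kind.

\subsection{Other related literature}
The closest earlier work is \cite{IR}, and we use both its Lie algebra structure on $\bigoplus_\rho\CO(D_\rho)$ and its formalism for deformation functors. Split $\PP^1$-bundles were used to produce obstructed toric varieties in \cite{FPR} and \cite{IR}. R.~Vakil's ``Murphy's law'' \cite{vakil} shows that many deformation spaces have arbitrarily bad singularities of finite type. That is a different phenomenon from ours, since smoothness of an explicitly given scheme of finite type is decidable. See \cite{poonen} for a survey of undecidable problems in geometry and elsewhere.

Simulating machines by piecewise affine maps acting on digit expansions goes back to \cite{moore,KCG}. Minima of non-negative linear maps are closely related to Bellman operators, whose iteration is studied from an algorithmic viewpoint in \cite{BKNPS,VW}. The device of removing negative coefficients by adding a common dominant term appears in \cite{BKNPS}. Two further ideas served as models, although we use no results about them. The cycle of walls resembles M.~Kato's construction of surfaces from contracting germs \cite{kato}, and restricting a cohomology class to a family of rational curves is the Penrose transform \cite{EPW}.

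\subsection{Organization}
In \S\ref{sec:def} we fix notation and construct $X$ from $(Y,L,C)$. In \S\ref{sec:rec} we encode Turing machines by recurrences. The fan of $Y$ is built in \S\ref{sec:fan}. In \S\ref{sec:comp} we compute the obstruction equation and prove the main results.

\section{Deformation functors}\label{sec:def}
\subsection{Preliminaries}\label{sec:prelim}
We follow \cite{sernesi} for deformation theory and \cite{cls} for toric geometry. A sheaf of Lie algebras $\mcK$ defines a deformation functor $\rF_\mcK$. Its value on a local Artinian ring $A$ is the set of \v{C}ech one-cocycles with values in $\exp(\mcK\otimes\mfm_A)$, up to equivalence. For $X$ smooth, $\rF_{\T_X}\cong\Def_X$. Obstructions to lifting cocycles lie in $H^2(\mcK)$. A morphism of sheaves of Lie algebras that is surjective on $H^1$ and injective on $H^2$ induces a smooth morphism of functors. For these facts see \cite[\S2.3]{IR}. If $R$ is a complete local Noetherian $\KK$-algebra and $\Hom(R,-)\to\Def_X$ is smooth, then $R$ is a power series ring over the hull.

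Let $\Sigma$ be a smooth complete fan, and write $n_\rho$ for the primitive generator of a ray $\rho$. If $\sigma$ is a union of cones of $\Sigma$, we write $U_\sigma\subseteq X_\Sigma$ for the corresponding open set. To a function $\phi$ that is integral and linear on each cone we attach the line bundle $\CO(\phi)=\CO(\sum_\rho\phi(n_\rho)D_\rho)$. A character $\chi^u$ is a section of $\CO(\phi)$ over $U_\sigma$ exactly when $u+\phi\geq0$ on $\sigma$. By \cite[Theorem 9.1.3]{cls},
\begin{equation}\label{eq:cohom}
H^k(U_\sigma,\CO(\phi))_u\cong\widetilde H^{k-1}\big(\{p\in\sigma: u(p)+\phi(p)<0\},\KK\big).
\end{equation}
The \emph{Courant function} of $\rho$ is the function $\phi$ with $\phi(n_\rho)=1$ that vanishes on all other rays. For $k\geq1$ we have $H^k(X_\Sigma,\CO)=0$, and the Euler sequence gives
\begin{equation}\label{eq:euler}
H^k(X_\Sigma,\T_{X_\Sigma})\cong\bigoplus_\rho H^k(X_\Sigma,\CO(D_\rho)).
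\end{equation}
Here the section $\chi^u$ of $\CO(D_\rho)$ is sent to the derivation $\chi^m\mapsto m(n_\rho)\chi^{m+u}$, see \cite[\S4.4]{IR}.

\subsection{A single obstruction equation}\label{sec:single}
Let $Y$ be a smooth complete toric variety of dimension $l+1\geq3$, and let $L$ be a line bundle with
\[H^2(Y,\T_Y)=H^2(Y,L)=0.\]
Suppose that $Y$ has an invariant open subset $U\cong\PP^1\times\Aff^l$ on which $L$ is the pullback of $\CO_{\PP^1}(-2)$. Then $H^0(Y,L)=0$, and we may identify $H^1(U,L)$ with the coordinate ring $\KK[y]=\KK[y_1,\ldots,y_l]$ of $\Aff^l$.

Let $\pi:Z\to Y$ be the blowup of $C=\PP^1\times\{0\}$, with exceptional divisor $E$, and let $E'$ be the $(-1)$-curve on the Hirzebruch surface $\FF_1$. We set
\begin{equation}\label{eq:X}
\mcM=(\pi^*L)(-E)\boxtimes\CO(E'),\qquad X=\PP_{Z\times\FF_1}(\CO\oplus\mcM).
\end{equation}
This is a smooth complete toric variety of dimension $\dim Y+3$.

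Let $(\mathcal Y,\mathcal L)$ be a formal deformation of $(Y,L)$ over a power series ring $\KK[[t]]$ in finitely many variables. Assume that its Kodaira--Spencer map to $H^1(Y,\T_Y)$ is surjective, and fix a trivialization of $(\mathcal Y,\mathcal L)$ over $U$. Let $\alpha^{(1)},\ldots,\alpha^{(b)}\in H^1(\mathcal Y,\mathcal L)$ lift a basis of $H^1(Y,L)$, and let $F_i\in\KK[y][[t]]$ be the restriction of $\alpha^{(i)}$ to $U$.

\begin{prop}\label{prop:single}
We have $\dim H^2(X,\T_X)\leq1$, and
\[R=\KK[[t,y,s_1,\ldots,s_b]]\big/\langle s_1F_1+\cdots+s_bF_b\rangle\]
is a power series ring over the hull of $\Def_X$.
\end{prop}
\begin{proof}
Let $\T'\subset\T_Y$ be the sheaf of vector fields tangent to $C$. Let $\mathcal A$ be the sheaf of first order differential operators on $L$ with symbol in $\T'$; it is an extension of $\T'$ by $\CO_Y$. Set $\mcK=\mathcal A\ltimes I_CL$, and let $\varpi:X\to Y$ be the projection. Automorphisms of $(Y,C,L)$ act on $X$, and sections of $I_CL$ act by translation in the fibers of $\mcM$. This embeds $\mcK$ in $\varpi_*\T_X$ as a sheaf of Lie algebras.

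The derived pushforward of $\T_X$ to $Z\times\FF_1$ is a sheaf filtered with quotients $\mcM$, $\CO$, $\mcM^{-1}$, and the pullbacks of $\T_Z$ and $\T_{\FF_1}$. On $\FF_1$, the only cohomology of $\CO(E')$ is $H^0=\KK$, the bundle $\CO(-E')$ has no cohomology, and $\T_{\FF_1}$ has no higher cohomology. Also $R\pi_*\CO(-E)=I_C$. Finally $R\pi_*\T_Z=\T'$, because the cokernel of $\T_Z\to\pi^*\T_Y$ is the universal quotient bundle on $E$, which pushes forward to the normal bundle $N_C$. The five quotients therefore have derived pushforwards to $Y$ equal to
\[I_CL,\qquad \CO_Y,\qquad 0,\qquad \T',\qquad H^0(\FF_1,\T_{\FF_1})\otimes\CO_Y.\]
Thus $\T_X$ has no higher direct images under $\varpi$, and $\varpi_*\T_X/\mcK$ is a trivial bundle. It follows that $H^k(Y,\mcK)\to H^k(X,\T_X)$ is surjective for $k=1$ and bijective for $k=2$, so $\rF_\mcK\to\Def_X$ is smooth. Since $H^1(C,N_C)=0$, we have $H^2(Y,\mathcal A)=0$. Moreover, $H^2(Y,I_CL)$ is a quotient of $H^1(C,L|_C)\cong\KK$. This proves the first claim.

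Because $H^0(Y,I_CL)=0$, the set $\rF_\mcK(A)$ classifies deformations $(Y_A,C_A,L_A)$ of $(Y,C,L)$ together with a class in
\[H^1(Y_A,I_{C_A}L_A)=\ker\big(H^1(Y_A,L_A)\to H^1(C_A,L_A|_{C_A})\big)\]
that reduces to zero on $Y$. Suppose that $(Y_A,L_A)$ is induced by a map $\KK[[t]]\to A$. The deformations of $C$ in $Y_A$ are the curves $\PP^1\times\{y\}$ with $y\in\mfm_A^{\oplus l}$. As $H^0(Y,L)=0$, the $\alpha^{(i)}$ form an $A$-basis of $H^1(Y_A,L_A)$. The class $\sum s_i\alpha^{(i)}$ restricts to $\sum s_iF_i(t,y)$ on $\PP^1\times\{y\}$. Hence the choices of curve and class correspond bijectively to the extensions of $\KK[[t]]\to A$ to $R$. This defines a morphism $\Hom(R,-)\to\rF_\mcK$.

To see that it is smooth, take a small extension $A'\to A$, a map $R\to A$, and a lifting to $A'$ of the induced object. By surjectivity of the Kodaira--Spencer map, we can lift $\KK[[t]]\to A$ to $A'$ so as to induce the given lifting of $Y_A$. The liftings of $L_A$ then agree too, as $H^1(Y,\CO_Y)=0$. The given curve and class now determine lifts of the images of $y$ and $s$. So $\Hom(R,-)\to\Def_X$ is smooth.
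\end{proof}

\section{Recurrences}\label{sec:rec}
\subsection{Queue automata}
A \emph{queue automaton} has finitely many states and finitely many letters, both of which we label by non-negative integers. For each pair of a state and a letter it has one \emph{instruction} $\iota$. We write $(p_\iota,s_\iota)$ for the pair; the instruction specifies a new state $p'_\iota$ and a non-empty word $o_\iota$. A \emph{configuration} is a state together with a non-empty word. The successor of $(p;s_1\cdots s_l)$ is $(p'_\iota;s_2\cdots s_l\,o_\iota)$, where $(p_\iota,s_\iota)=(p,s_1)$. We call a configuration \emph{null} if its state and all of its letters are $0$.

\begin{lemma}\label{lemma:queue}
There is a queue automaton with the following property. Given $\TM$, one can compute a configuration $\gamma_0$ whose run $\gamma_0,\gamma_1,\ldots$ contains no null configuration if $\TM$ does not halt. If $\TM$ halts, exactly one $\gamma_k$ is null, and $k$ is a positive multiple of $3$.
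\end{lemma}
\begin{proof}
If the words $o_\iota$ may be empty, it is classical that queue automata simulate Turing machines, see \cite[Chapter 1]{manna}. Take one that simulates a universal machine and does not use the label $0$. Add letters $0$ and $\$$ which, during the simulation, are moved from the front of the word to the back without changing the state. Put one $\$$ in the initial word, and append $0$ whenever the original automaton appends nothing. Record the time modulo $3$ in the state.

When the simulation halts, rotate the word until $\$$ is at the back. Then replace each letter by $0$, up to and including $\$$. Continue rotating, and enter the state $0$ at a time divisible by $3$. Finally pass to a non-zero state that is never left.
\end{proof}

\subsection{A concave recurrence}
From now on $r=21$. Let $N_0=\ZZ^r$, with basis $e_c$ indexed by $c\in\ZZ/r$. Let $M_0$ be the dual lattice, with dual basis $x_c$. Given integers $z_i$ for $i\geq 2-r$, we set
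\[\bz_j=\sum_{i=j-r+2}^{j}z_ie_i\in N_0\qquad(j\geq0).\]

\begin{prop}\label{prop:rec}
There are finite non-empty sets $\mcF_c\subset M_0$ for $c\in\ZZ/r$, and a form $m_*\in M_0$, all independent of $\TM$, with the following properties.
\begin{enumerate}
\item Each $f\in\mcF_c$ has non-negative coefficients and does not involve $x_c$ or $x_{c+1}$. Its coefficient of $x_{c-1}$ is at least $4$.
\item The form $m_*$ has non-negative coefficients. It involves $x_0$ but not $x_1$.
\item Given $\TM$, one can compute integers $z_{2-r},\ldots,z_0$ such that in the recurrence
\[z_j=\min_{f\in\mcF_j}f(\bz_{j-1})\qquad(j\geq1)\]
each minimum is attained by a unique form, and such that the next property holds.
\item We have $m_*(\bz_j)\geq0$ for all positive multiples $j$ of $r$. Equality holds for exactly one such $j$ if $\TM$ halts, and for none otherwise.
\end{enumerate}
\end{prop}
\begin{proof}
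We use the automaton of Lemma \ref{lemma:queue}. For a large integer $\lambda$ and a word $o=s_1\cdots s_l$, put $\xi(o)=\sum_i s_i\lambda^{1-i}$ and $\eta(o)=\lambda^{1-l}$. We regard $\xi$, $\eta$ and the state $p$ as functions on configurations. They are bounded independently of $\lambda$, and $\xi=s_1+O(\lambda^{-1})$. The instruction $\iota$ replaces them by
\[\xi'=\lambda(\xi-s_\iota)+\xi(o_\iota)\eta,\qquad\eta'=\eta(o_\iota)\eta,\qquad p'=p'_\iota.\]

Let $V_0$ be the $\QQ$-span of the polynomials $\xi\eta,\eta^2,\xi,\eta,p,1$. Set $Q=\xi^2+p^2$ and $V=\QQ Q\oplus V_0$. Define a linear map $T_\iota:V\to V$ by the above substitution on $V_0$, and by
\[T_\iota Q=\xi'^2+p'^2+\lambda^2(p-p_\iota)^2.\]
If $\iota$ is the instruction that applies to $\gamma_{k-1}$, then $(T_\iota P)(\gamma_{k-1})=P(\gamma_k)$ for all $P\in V$. For fixed $P\in Q+V_0$ and any $\iota$ we have, coefficientwise,
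\begin{equation}\label{eq:dominant}
T_\iota P=\lambda^2Q_\iota+O(\lambda),\qquad Q_\iota=(\xi-s_\iota)^2+(p-p_\iota)^2\in Q+V_0.
\end{equation}

Choose a simplex in the affine space $Q+V_0$ that contains $Q$ and all $Q_\iota$ in its interior. Its vertices $P_1,\ldots,P_7$ form a basis of $V$, in which $Q$ and the $Q_\iota$ have positive coordinates. By \eqref{eq:dominant}, so do all $T_\iota P_i$ once $\lambda$ is large. On any configuration, $Q_\iota=O(\lambda^{-2})$ if $\iota$ applies, and $Q_\iota\geq1-O(\lambda^{-1})$ if it does not. We may therefore fix $\lambda$, independently of $\TM$, so that also
\[P_i(\gamma_k)=\min_\iota\,(T_\iota P_i)(\gamma_{k-1}),\]
with the minimum attained only by the instruction that applies.

Set $P_1'=P_1$ and $P_i'=P_i+\theta P'_{i-1}$ for $i>1$. Here $\theta>0$ is rational and so small that $Q$ and all $T_\iota P_i$ still have positive coordinates in the basis $P_1',\ldots,P_7'$. For $k\geq0$, $1\leq i\leq7$ and $j=7(k-1)+i$, put $z'_j=P_i'(\gamma_k)$. If $k\geq1$, then
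\[z'_j=\min_\iota\,(T_\iota P_i)(\gamma_{k-1})+\theta z'_{j-1},\]
where the last term is omitted for $i=1$. This expresses $z'_j$ as a uniquely attained minimum of non-negative rational linear forms in $z'_{j-1},\ldots,z'_{j-6-i}$. The forms depend only on $j$ modulo $7$, and each has a positive coefficient of $z'_{j-1}$.

Choose an integer $K$ whose product with each non-zero coefficient is an integer that is at least $4$. Let $z_j=K'K^jz'_j$ for $j\geq-6$, where the positive integer $K'$ makes $z_{-6},\ldots,z_0$ integral, and let $z_j=0$ for $j<-6$. Since $6+i\leq r-2$, this gives (i) and (iii). Finally, $Q(\gamma_k)$ is a positive multiple of a fixed combination of $z_{7k-6},\ldots,z_{7k}$ with positive integer coefficients. Let $m_*$ be the same combination of $x_{-6},\ldots,x_0$. As $Q$ is non-negative and vanishes exactly on null configurations, (ii) and (iv) follow.
\end{proof}

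\section{The fan}\label{sec:fan}
\subsection{Walls}
Let $N=N_0\oplus\ZZ^3$. We write points of $N_\RR$ as $p=(x,w)$, set $|w|=|w_1|+|w_2|+|w_3|$, and regard elements of $M_0$ as functions on $N_\RR$. Let $d\geq4$ bound the sum of the coefficients of $m_*$ and of each form in each $\mcF_c$. For an integer $\Lambda\geq2d$ and $c\in\ZZ/r$, define
\begin{gather*}
n_c=e_c-\Lambda e_{c+1},\qquad \ell_c=\Lambda x_c+x_{c+1},\\
E_c=\{f-x_c: f\in\mcF_c\},\qquad\mu_c=\min_{u\in E_c}u,\\
h_c=\ell_c+\min_{j\neq c,c+1}\min\{\Lambda^2x_j,\,-2\Lambda x_j,\,-\Lambda^2|w|\}.
\end{gather*}
Note that $u(n_c)=-1$ for all $u\in E_c$, and that $h_c$ is invariant under translation by $n_c$. We use one more index $*$, for which we set
\[\mu_*=m_*-|w|,\qquad h_*=x_1+\min_{j\neq1}\min\{2\Lambda x_j,\,-4x_j,\,-2\Lambda|w|\}.\]
For $c\in\ZZ/r\cup\{*\}$, the \emph{pocket} and the \emph{wall} with index $c$ are
\[P_c=\{h_c\geq0,\ \mu_c\leq0\},\qquad W_c=\{h_c=0,\ \mu_c\leq0\}.\]
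Finally, let $\one=\sum_ce_c$ and let $\Pi$ be the half-plane $\RR e_2+\RR_{\geq0}\one$.

\begin{lemma}\label{lemma:walls}
For $\Lambda\gg0$, the following hold for all $p\neq0$ and $c\in\ZZ/r$.
\begin{enumerate}
\item If $h_c(p)\geq0$, then $\ell_c(p)\geq0$ and $|x_j|<\max\{|x_c|,|x_{c+1}|\}$ for $j\neq c,c+1$. If $h_*(p)\geq0$, then $|x_j|<x_1$ for $j\neq1$.
\item If $p\in P_{c-1}$ and $\mu_c(p)\leq0$, then $h_c(p)>0$.
\item If $p\in P_0$ and $\mu_*(p)\leq0$, then $h_*(p)>0$. If $h_*(p)\geq0$, then $h_1(p)>0$.
\item The point $p$ lies on at most one of the $r+1$ walls, and on none if $p\in\Pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
The inequality $h_c\geq0$ says that
\begin{equation}\label{eq:box}
-\ell_c/\Lambda^2\leq x_j\leq\ell_c/(2\Lambda)\quad(j\neq c,c+1),\qquad|w|\leq\ell_c/\Lambda^2.
\end{equation}
It forces $\ell_c\geq0$, with equality only on $\RR n_c$. Since $\ell_c\leq(\Lambda+1)\max\{|x_c|,|x_{c+1}|\}$, the first part of (i) follows. The second part is immediate.

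For (ii), if $\ell_{c-1}(p)=0$ then $p$ is a positive multiple of $n_{c-1}$. This is impossible because $\mu_c(n_{c-1})>0$. So we may scale to have $\Lambda x_{c-1}+x_c=1$. From \eqref{eq:box} and $\mu_{c-1}\leq0$ we get $x_j\geq-d\Lambda^{-2}$ for all $j\neq c$. Now $\mu_c\leq0$ gives
\[1-\Lambda x_{c-1}=x_c\geq4x_{c-1}-d^2\Lambda^{-2}.\]
For large $\Lambda$ it follows that $x_{c-1}\leq1/(\Lambda+3)$, hence $x_c\geq3/(\Lambda+3)$ and $\ell_c>2$. So all the inequalities \eqref{eq:box} for the index $c$ hold strictly, except possibly the lower bound on $x_{c-1}$. But if $x_{c-1}<0$, then $x_c>1$ and $\ell_c>\Lambda-1\geq d\geq-\Lambda^2x_{c-1}$.

For (iii), we have $\mu_*(n_0)>0$, so we may again scale to have $\Lambda x_0+x_1=1$. Then $x_j\geq-d\Lambda^{-2}$ for $j\neq1$, and
\[x_0-d^2\Lambda^{-2}\leq m_*\leq|w|\leq\Lambda^{-2}.\]
Hence $x_0=O(\Lambda^{-2})$, and \eqref{eq:box} gives $h_*=1+O(\Lambda^{-1})>0$. If instead $h_*(p)\geq0$, then $\ell_1>\Lambda x_1/2$, so $h_1>\Lambda h_*/2\geq0$.

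By (i), the walls $W_c$ and $W_{c'}$ with $c\neq c'$ in $\ZZ/r$ can share the point $p$ only if $c'=c\pm1$. Likewise $W_*$ can share it only with $W_0$ or $W_1$. These cases are excluded by (ii) and (iii). Now let $p\in\Pi$, so that $w=0$ and $x_j=a\geq0$ for all $j\neq2$. By (i), $p$ could only lie on $W_1$ or $W_2$. If $\mu_1(p)\leq0$, then $a=0$ and $h_1(p)=x_2\neq0$. If $\mu_2(p)\leq0$, then $x_2\geq4a$ and $h_2(p)=\Lambda x_2+a-2\Lambda a>0$.
\end{proof}

\subsection{Stars}
Fix $\Lambda$ as in Lemma \ref{lemma:walls}. We now thicken the walls. For a positive integer $\kappa$ and $c\in\ZZ/r\cup\{*\}$, set
\[S_c=\{\mu_c+\kappa|h_c|\leq0\},\qquad\phi_c=\max\{0,\,-\mu_c-\kappa|h_c|\}.\]
For $c\in\ZZ/r$, the set $S_c$ will be the star of the ray through $n_c$, and $\phi_c$ will be its Courant function. The line bundle $L$ will be given by
\[\psi=\phi_*-|w|=\max\{-|w|,\,-m_*-\kappa|h_*|\}.\]
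We call a subset of $N_\RR$ \emph{clear} if $\phi_c$ vanishes on it for all $c\in\ZZ/r$.

Let $\varepsilon=(1,0,0)\in\ZZ^3$. We say that $(v,a\varepsilon)$ lies \emph{over} $v\in N_{0,\RR}$ at \emph{height} $a$. For $c\in\ZZ/r$ and $\mu_c(v)\leq0$, let $p_c^\pm(v)$ be the point over $v$ at height $\Lambda^{-2}(\ell_c(v)\mp\mu_c(v)/\kappa)$. For $u\in E_c$, let
\[\sigma^\pm_{c,u}=\{p=(x,a\varepsilon)\in S_c\ :\ a\geq0,\ \ \mu_c(p)=u(p),\ \ h_c(p)=\ell_c(p)-\Lambda^2a,\ \ \pm h_c(p)\leq0\}.\]
These are convex polyhedral cones containing $n_c$, on which $\phi_c$ is linear. They lie just above and just below the roof of the pocket $P_c$.

\begin{lemma}\label{lemma:vertical}
For $\kappa\gg0$, the $r+1$ sets $S_c$ meet each other, $\Pi$, and $\{0\}\times\RR^3$ only in the origin. Moreover, there are open conical neighborhoods $O_j\subset N_{0,\RR}$ of the vectors $e_j$ with the following properties.
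\begin{enumerate}
\item Let $u\in E_c$. If $v\in O_c\cup O_{c+1}$ and $u(v)=\mu_c(v)\leq0$, then $p_c^\pm(v)\in\sigma^\pm_{c,u}$. Also $p_c^+(n_c)\in\sigma^+_{c,u}$.
\item If $v\in O_j\cup\{n_j\}$, then $\mu_j(v)<0$. The half-line going up from $p_j^+(v)$ is clear, and $\psi<0$ on it.
\item Let $v\in O_j$ and $\mu_{j-1}(v)\leq0$. Then $p^+_{j-1}(v)$ has positive height and lies below $p_j^-(v)$, and the segment $I$ joining them is clear. If $\mu_{j-1}(v)=0$, the segment from $(v,0)$ to $p^+_{j-1}(v)$ is clear too.
\item In (iii), if $j\neq1$ then $\psi=-|w|$ at all points over $v$. If $j=1$, then $m_*+\psi\leq0$ on $I$, with strict inequality at both ends. In that case $h_*$ is positive at the lower end and negative at the upper end.
\item None of the $r+1$ sets $S_c$ has a point over $-O_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $\kappa\to\infty$, the closed cones $S_c$ decrease to $W_c$. By compactness of the unit sphere, the first claim follows from Lemma \ref{lemma:walls}(i) and (iv). Apply the same reasoning to the cones $\RR_{\geq0}v\times\RR^3$, using Lemma \ref{lemma:walls}(i). We find that only $S_j$ has points over $n_j$, and that no $S_c$ has points over a neighborhood of $-e_2$. Over a neighborhood of $e_j$ only $S_{j-1}$, $S_j$ and, if $j=1$, $S_*$ can have points.

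Over $e_j$, the linear pieces of $h_{j-1}$ that do not involve $w$ equal $1$, and $\mu_{j-1}=0$. The corresponding pieces of $h_j$ equal $\Lambda$, and $\mu_j=-1$. Let $v$ be near $e_j$, let $c\in\{j-1,j\}$, and suppose $\mu_c(v)\leq0$. Then the points of $S_c$ over $v$ of height $a\geq0$ form exactly the segment from $p_c^-(v)$ to $p_c^+(v)$, and $h_c=\ell_c-\Lambda^2a$ on this segment. For $v=e_j$, the endpoints have height $\Lambda^{-2}$ if $c=j-1$, and heights $\Lambda^{-1}\pm\Lambda^{-2}/\kappa$ if $c=j$.

Over $e_1$ at height $a\geq0$ we have $m_*=0$ and $h_*=1-2\Lambda a$. The points of $S_*$ there have height close to $(2\Lambda)^{-1}$, so they lie strictly between those of $S_0$ and those of $S_1$. This persists for $v$ near $e_1$. Over $n_j$ at height $a\geq0$ we have $h_j=-\Lambda^2a$ and $\mu_j=-1$. All the claims can be read off from these descriptions.
\end{proof}

\subsection{Completing the fan}\label{sec:complete}
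Fix $\kappa$ and the $O_j$. So far nothing depends on $\TM$. Now take the sequence $z_j$ attached to $\TM$ by Proposition \ref{prop:rec}. Given an integer $B_0$, define
\[k_j=B_{j-1}-z_j,\qquad B_j=\Lambda k_j+z_{j+1-r}\qquad(j\geq1),\]
and set $v_j=\bz_j+B_je_{j+1}$ for $j\geq0$. For $j\geq1$ we then have
\begin{equation}\label{eq:orbit}
v_{j-1}=v_j+k_jn_j,\qquad\mu_j(v_j)=0.
\end{equation}
There is a unique $u_j\in E_j$ with $u_j(v_j)=0$. It agrees with $\mu_j$ near $v_j$ and near $v_{j-1}$. If $r$ divides $j$, then $m_*(v_j)=m_*(\bz_j)$.

Put $z=1+\max_{i\leq0}|z_i|$, so that $|z_j|\leq zd^j$ for $j\geq0$. Take $B_0=\Theta z$ for an integer $\Theta\geq2d+1$. By induction,
\[k_j\geq(\Theta-d)zd^{j-1}>0,\qquad B_j\geq\Theta zd^j.\]
Thus every coordinate of $v_j/B_j-e_{j+1}$ has absolute value at most $1/\Theta$. Set $\nu=(v_1,\varepsilon)\in N$. We may fix $\Theta$, independently of $\TM$, so large that:
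\begin{itemize}
\item $v_j\in O_{j+1}$ for all $j\geq0$;
\item $p_1^+(v_1)$ has height at least $1$;
\item the half-plane $\RR\nu+\RR_{\geq0}\one$ meets each of the $r+1$ sets $S_c$ only in the origin.
\end{itemize}

\begin{prop}\label{prop:fan}
Given $\TM$, one can compute a smooth complete fan $\Sigma$ in $N_\RR$ such that:
\begin{enumerate}
\item for $c\in\ZZ/r$, the vector $n_c$ spans a ray with Courant function $\phi_c$, and each $\sigma^\pm_{c,u}$ is a union of cones;
\item $\psi$ is linear on each cone;
\item there are two maximal cones $\tau+\RR_{\geq0}\nu$ and $\tau-\RR_{\geq0}\nu$ with common facet $\tau$, which meet each of the $r+1$ sets $S_c$ only in the origin.
\end{enumerate}
\end{prop}
\begin{proof}
Let $c\in\ZZ/r$. Consider the forms $w_i$, the linear pieces of $h_c$, their differences, and the differences of elements of $E_c$. All of them vanish on $n_c$. Choose a smooth complete fan for the lattice $N/\ZZ n_c$ refining the hyperplane arrangement that they define. The map $p\mapsto p+(\mu_c+\kappa|h_c|)(p)\,n_c$ induces a section of $N_\RR\to N_\RR/\RR n_c$ with image $\partial S_c$, and this section is integral and linear on each cone. Lifting the cones and joining them to $n_c$ gives a smooth fan with support $S_c$ satisfying (i). Choose also a smooth fan with support $S_*$ on whose cones $\phi_*$ and $|w|$ are linear. These fans do not depend on $\TM$.

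Let $\tau$ be a smooth cone of codimension one in $N_\RR$, contained in $\{w_1=0,\ w_2,w_3\geq0\}$ and close to the ray through $\one$. Then $\tau+\RR\nu$ meets the $S_c$ only in the origin. The cones $\tau\pm\RR_{\geq0}\nu$ are smooth, since $w_1(\nu)=1$.

The cones chosen so far form a smooth fan. It is contained in a complete rational fan, see \cite{rohrer}. Subdivide the latter by the hyperplanes $w_i=0$, and then resolve its singularities without subdividing smooth cones \cite[Theorem 11.1.9]{cls}. Neither step affects the chosen cones, so the result satisfies (i)--(iii). These conditions can be checked for any given fan, so a suitable $\Sigma$ can be found by enumerating fans.
\end{proof}

\subsection{Cohomology}
\begin{lemma}\label{lemma:H2}
For $u\in M_0$ and $c\in\ZZ/r$, we have
\[H^2(X_\Sigma,\CO(\phi_c))_u=H^2(X_\Sigma,\CO(\psi))_u=0.\]
\end{lemma}
\begin{proof}
By \eqref{eq:cohom}, we must show that $H^1(V,\KK)=0$ when $V$ is one of the open sets
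\begin{equation}\label{eq:V}
\begin{aligned}
\{u+\phi_c<0\}&=\{u<0\}\cap\{u-\mu_c<\kappa|h_c|\},\\
\{u+\psi<0\}&=\{u<|w|\}\cap\{u-m_*<\kappa|h_*|\}.
\end{aligned}
\end{equation}
Removing the locus $w=0$, which has codimension three, does not change $H^1$. What remains is the product of a two-sphere with a set
\[V'=\{(x,a)\in\Delta: f(x)<|h(x,a)|\}\subseteq N_{0,\RR}\times\RR_{>0},\]
where $a=|w|$. Here $\Delta$ is open, convex, and stable under increasing $a$. The function $f$ is convex. The function $h$ is concave, is non-increasing in $a$, and tends to $-\infty$ as $a\to\infty$.

Cover $V'$ by $V_1=\Delta\cap\{f<h\}$ and $V_2=\Delta\cap\{f<\max\{0,-h\}\}$. Both $V_1$ and $V_1\cap V_2=V_1\cap\{f<0\}$ are convex. The open set $V_2$ has the same projection to $N_{0,\RR}$ as $\Delta$, and the fibers are half-lines. So $V_2$ is empty or contractible, and the Mayer--Vietoris sequence gives $H^1(V',\KK)=0$.
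\end{proof}

\subsection{Removing unwanted deformations}
We have no control over the other rays of $\Sigma$, or over degrees outside $M_0$. We eliminate their contributions by raising the dimension.

\begin{prop}\label{prop:Y}
From $\Sigma$ one can compute a smooth complete fan $\Sigma'\supset\Sigma$ for the lattice $N'=N\oplus\ZZ^{16}$, and a retraction $N'_\RR\to N_\RR$ that commutes with the projections to $N_{0,\RR}$ and maps each cone to a cone by an integral linear map. Extend $\phi_c$, $\psi$ and the $h_c$ to $N'_\RR$ by this retraction, and set $Y=X_{\Sigma'}$ and $L=\CO(\psi)$. Then:
\begin{enumerate}
\item $\phi_c$ is the Courant function of $n_c$, for $c\in\ZZ/r$;
\item $H^2(Y,\T_Y)=H^2(Y,L)=0$, and
\[H^1(Y,\T_Y)=\bigoplus_{c\in\ZZ/r,\ u\in M_0}H^1(Y,\CO(\phi_c))_u,\qquad H^1(Y,L)=\bigoplus_{u\in M_0}H^1(Y,L)_u;\]
\item $\Sigma'$ has maximal cones $\tau_\pm=\tau'\pm\RR_{\geq0}\nu$ with common facet $\tau'$, on which all $\phi_c$ vanish.
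\end{enumerate}
\end{prop}
\begin{proof}
Let $b_1,\ldots,b_l$ be the ray generators of $\Sigma$ other than the $n_c$, with Courant functions $\omega_1,\ldots,\omega_l$. Start with the fan of $X_\Sigma\times\PP^1$ in $N\oplus\ZZ e$, and perform the star subdivisions at $b_1+e,\ldots,b_l+e$ in turn. Call the resulting smooth variety $Y_1$. Let $k$ be the last coordinate, and put $\delta_i=\max\{0,k-\omega_1-\cdots-\omega_i\}$. The Courant function of $n_c$ is still $\phi_c$. Those of $b_i+e$, $b_i$, $e$ and $-e$ are
\[\min\{\omega_i,\delta_{i-1}\},\qquad\omega_i-\min\{\omega_i,\delta_{i-1}\},\qquad\delta_l,\qquad\max\{0,-k\}.\]
Each function $\phi$ in this list is non-negative and monotone in $k$, and vanishes for $k\gg0$ or for $k\ll0$. For $u\in M_0$, the set $\{u+\phi<0\}$ is therefore homotopy equivalent to $\{u<0\}$. So $\CO(\phi)$ has no higher cohomology in degree $u$. The bundles $\CO(\phi_c)$ and $\CO(\psi)$ have the same cohomology on $Y_1$ as on $X_\Sigma$.

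Let $T$ be the four-dimensional subtorus corresponding to $\ZZ^3\oplus\ZZ e$. The characters trivial on $T$ form $M_0$. Let $B=(\PP^3)^5$, and identify the character lattice of $T$ with $\{a\in\ZZ^5:\sum a_i=0\}$. Let $Y\to B$ be the bundle with fiber $Y_1$ associated with the $T$-torsor whose line bundles are the $\CO_B(a)$. It is a smooth complete toric variety. Its cones are the sums of a cone of $Y_1$ and the graph, over a cone of $B$, of a piecewise linear map $\vartheta:\RR^{15}\to\RR^3\oplus\RR e$. The retraction is $(p,p')\mapsto p-\vartheta(p')$, followed by the projection along $e$. Claim (i) is now clear. For (iii), let $\tau'$ be the sum of $\tau$, the ray through $-e$, and the graph over a maximal cone of $B$.

If $a\neq0$, then some $a_i$ is negative, so $H^i(B,\CO_B(a))=0$ for $i\leq2$. A $T$-linearized line bundle $\mathcal N$ on $Y_1$ induces a line bundle on $Y$, whose direct images on $B$ are sums of bundles $\CO_B(a)$, one for each weight vector in the cohomology of $\mathcal N$. By the Leray spectral sequence, its $H^i$ equals $H^i(Y_1,\mathcal N)^T$ for $i\leq2$. By \eqref{eq:cohom}, the degrees in $M_0$ account for all of this space. The remaining invariant prime divisors of $Y$ are pulled back from hyperplanes, and have no higher cohomology. Claim (ii) follows from \eqref{eq:euler} and Lemma \ref{lemma:H2}.
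\end{proof}

The variety $Y$ has dimension $40$. The open set $U=U_{\tau_+}\cup U_{\tau_-}$ is isomorphic to $\PP^1\times\Aff^{39}$. Since $\psi(\pm\nu)=-1$, the bundle $L$ has degree $-2$ on the first factor. We are thus in the situation of \S\ref{sec:single}.

\section{The obstruction equation}\label{sec:comp}
\subsection{Setup}\label{sec:setup}
By a \emph{cell} we mean a cone of $\Sigma'$ or one of the cones $\sigma^\pm_{c,u}$. An intersection of cells is a convex union of cones on which the $\phi_c$ and $\psi$ are linear. By \eqref{eq:cohom}, the cover of $Y$ indexed by the cells computes the cohomology of $\CO(\phi_c)$ and of $L$. In this section $c$ always ranges over $\ZZ/r$.

For $u\in M_0$, let $\partial(c,u)$ be the derivation $\chi^m\mapsto m(n_c)\chi^{m+u}$. Let $\G(U_\sigma)$ be the span of those $\partial(c,u)$ with $u+\phi_c\geq0$ on $\sigma$. It is closed under the Lie bracket by \cite[\S5.1]{IR}. By Proposition \ref{prop:Y}, $H^1(\G)=H^1(Y,\T_Y)$ and $H^2(\G)=0$. Since $\psi(n_c)=0$, the derivations in $\G(U_\sigma)$ preserve $L(U_\sigma)$, viewed as a space of Laurent polynomials. They also preserve $\KK[M_0]$.

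We single out some cocycles. Let $u\in E_c$. By \eqref{eq:V}, $h_c$ has no zeros on $V=\{u+\phi_c<0\}$. For a cell $\sigma$, put $\delta_\sigma=1$ if the convex set $\sigma\cap V$ is non-empty and $h_c>0$ on it. Otherwise put $\delta_\sigma=0$. Then
\begin{equation}\label{eq:theta}
(\delta_\sigma-\delta_{\sigma'})\,\partial(c,u)
\end{equation}
is a one-cocycle with values in $\G$. In the same way, the sign of $h_*$ on $\{m_*+\psi<0\}$ defines numbers $\delta^*_\sigma$ and a cocycle
\begin{equation}\label{eq:source}
(\delta^*_\sigma-\delta^*_{\sigma'})\,\chi^{m_*}
\end{equation}
with values in $L$. Its class is non-zero by \eqref{eq:cohom}, because both signs occur (Lemma \ref{lemma:vertical}(iv)).

Choose finitely many cocycles $\theta_i$ whose classes span $H^1(\G)$, including all those in \eqref{eq:theta}. As $H^2(\G)=0$, the first order cocycle $\sum t_i\theta_i$ lifts to a cocycle of automorphisms
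\[g_{\sigma\sigma'}\in\exp\big(\mfm\,\G(U_{\sigma\cap\sigma'})[[t]]\big),\]
where $\mfm$ is the maximal ideal of $\KK[[t]]$. These automorphisms glue a formal deformation $(\mathcal Y,\mathcal L)$ of $(Y,L)$ with surjective Kodaira--Spencer map. Since $\tau_+\cup\tau_-$ is convex and the $\phi_c$ vanish on it, $H^1(U,\G)=0$. After changing the trivializations over $U_{\tau_\pm}$, we may assume that $g_{\tau_+\tau_-}=1$.

Choose a basis of $H^1(Y,L)$ represented by cocycles with degrees in $M_0$, the first being \eqref{eq:source}. As $H^2(Y,L)=0$, they lift to cocycles $\alpha^{(1)},\ldots,\alpha^{(b)}$ for $\mathcal L$ with degrees in $M_0$. Let $\alpha$ be any one of these. Explicitly,
\[\alpha_{\sigma\sigma'}\in\big(L(U_{\sigma\cap\sigma'})\cap\KK[M_0]\big)[[t]],\qquad\alpha_{\sigma\sigma''}=\alpha_{\sigma\sigma'}+g_{\sigma\sigma'}\alpha_{\sigma'\sigma''}.\]
Our task is to compute the restriction $F$ of $\alpha$ to $U$.

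\subsection{Moving along vertical lines}
For $v\in N_{0,\RR}$ and $\varphi\in\KK[M_0][[t]]$, let $\ord_v\varphi$ be the infimum of $m(v)$ over the characters $\chi^m$ occurring in $\varphi$. We call an automorphism $g$ \emph{$v$-regular} if $u(v)\geq0$ for each $\partial(c,u)$ occurring in $\log g$. The $v$-regular automorphisms form a group, and they do not decrease $\ord_v$.

\begin{lemma}\label{lemma:transport}
Let $I\subset\{v\}\times\RR^3$ be a clear compact segment, and let $\sigma,\sigma'$ be cells meeting $I$. Then $g_{\sigma\sigma'}$ is $v$-regular, and $\ord_v\alpha_{\sigma\sigma'}\geq-\max_I\psi$.
\end{lemma}
\begin{proof}
Suppose first that $\sigma\cap\sigma'$ contains a point $p\in I$. Each $\partial(c,u)$ in $\log g_{\sigma\sigma'}$ satisfies $u(v)=u(p)\geq-\phi_c(p)=0$. Each $\chi^m$ in $\alpha_{\sigma\sigma'}$ satisfies $m(v)\geq-\psi(p)$. In general, join $\sigma$ to $\sigma'$ by a chain of cells whose consecutive intersections meet $I$, and use the cocycle relations.
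\end{proof}

The connected set $\{0\}\times(\RR^3\setminus\{0\})$ is clear, and $\psi<0$ on it. Taking $v=0$ in the lemma shows that $\alpha_{\sigma\sigma'}=0$ whenever both cells meet this set. Fix one such cell $\sigma_\infty$, and put $\alpha_\sigma=\alpha_{\sigma\sigma_\infty}$. Then
\begin{equation}\label{eq:split}
\alpha_\sigma=g_{\sigma\sigma'}\alpha_{\sigma'}+\alpha_{\sigma\sigma'}.
\end{equation}
A vertical half-line eventually lies in a cone containing $(0,\varepsilon)$ or $(0,-\varepsilon)$. Hence:

\begin{lemma}\label{lemma:escape}
If $\sigma$ meets a clear vertical half-line over $v$ on which $\psi<0$, then $\ord_v\alpha_\sigma>0$.\qed
\end{lemma}

We now follow the orbit $v_j$ of \S\ref{sec:complete}. For $j\geq1$, write $\sigma_j^\pm=\sigma^\pm_{j,u_j}$ and $\alpha_j^\pm=\alpha_{\sigma_j^\pm}$. We name two instances of \eqref{eq:split}:
\begin{equation}\label{eq:steps}
\alpha_j^+=G_j\alpha_{j+1}^-+\beta_j,\qquad\alpha_j^-=H_j\alpha_j^++\gamma_j.
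\end{equation}
The first compares a wall with the next one. The second compares the two sides of a wall.

\begin{lemma}\label{lemma:steps}
Let $j\geq1$.
\begin{enumerate}
\item We have $\ord_{n_j}\alpha_j^+\geq1$ and $\ord_{v_{j-1}}\alpha_j^+\geq1$.
\item Let $v$ be near $v_j$ with $u_j(v)\leq0$. Then $G_j$ is $v$-regular. If $r\nmid j$ then $\ord_{v_j}\beta_j\geq1$, and if $r\mid j$ then $\ord_v\beta_j\geq m_*(v)$.
\item Let $v$ be near $v_j$ with $u_j(v)=0$. Then $H_j$ is $v$-regular, and $\ord_{v_j}\gamma_j\geq1$.
\item Each $\partial(c,u)$ in $\log H_j$ has $u(n_j)\geq0$, or has $c=j$ and $u(n_j)=-1$. In particular, $H_j$ preserves the condition $\ord_{n_j}\geq0$. Also $\ord_{n_j}\gamma_j\geq0$.
\item The coefficient of $\partial(j,u_j)$ in $\log H_j$ lies in $\mfm\setminus\mfm^2$.
\item If $r\mid j$ and $\alpha=\alpha^{(1)}$, then $\beta_j\equiv\chi^{m_*}$ modulo $\mfm$.
\end{enumerate}
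\end{lemma}
\begin{proof}
We use Lemma \ref{lemma:vertical} throughout, together with the fact that $n_j$ and the $v_j$ are lattice points. For (i), apply Lemma \ref{lemma:escape} to the half-lines going up from $p_j^+(n_j)$ and $p_j^+(v_{j-1})$. For (ii), apply Lemma \ref{lemma:transport} to the segment from $p_j^+(v)\in\sigma_j^+$ to $p^-_{j+1}(v)\in\sigma^-_{j+1}$. For (iii), the point $p_j^+(v)=p_j^-(v)$ lies in $\sigma_j^+\cap\sigma_j^-$. It is clear, and $\psi<0$ there. For (iv), use the point $n_j\in\sigma_j^+\cap\sigma_j^-$.

The points $p_j^\pm(v_{j-1})\in\sigma_j^\pm$ satisfy $u_j+\phi_j=-k_j<0$ and $h_j=\mp k_j/\kappa$. So the cocycle \eqref{eq:theta} for $(j,u_j)$ takes the value $\partial(j,u_j)$ on the pair $(\sigma_j^-,\sigma_j^+)$. This gives (v). Similarly, Lemma \ref{lemma:vertical}(iv) shows that \eqref{eq:source} takes the value $\chi^{m_*}$ on $(\sigma_j^+,\sigma^-_{j+1})$ when $r\mid j$. This gives (vi).
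\end{proof}

\subsection{Vanishing}
\begin{prop}\label{prop:vanish}
Let $j_0\geq1$ and $\epsilon\in\{0,1\}$. Suppose that $m_*(v_j)\geq\epsilon$ for all multiples $j\geq j_0$ of $r$. Then $\ord_{v_j}\alpha_j^+\geq\epsilon$ for all $j\geq j_0$.
\end{prop}
\begin{proof}
We prove the claim modulo $\mfm^k$, for all $j\geq j_0$ at once, by induction on $k$. The case $k=0$ is empty. Assume the claim modulo $\mfm^k$, and let $j\geq j_0$. Write $\alpha^+_{j+1}=\varphi+\varphi'$, where $\varphi$ collects the characters with $m(v_{j+1})\geq\epsilon$. Then $\varphi'\equiv0$ modulo $\mfm^k$, so
\[\alpha^-_{j+1}\equiv(H_{j+1}\varphi+\gamma_{j+1})+\varphi'\mod\mfm^{k+1}.\]
By Lemma \ref{lemma:steps}(i), (iii) and (iv), the bracketed term has $\ord_{v_{j+1}}\geq\epsilon$ and $\ord_{n_{j+1}}\geq0$. By \eqref{eq:orbit}, it has $\ord_{v_j}\geq\epsilon$. Moreover $\ord_{v_j}\varphi'\geq1$ by Lemma \ref{lemma:steps}(i). Finally, $G_j$ is $v_j$-regular and $\ord_{v_j}\beta_j\geq\epsilon$ by Lemma \ref{lemma:steps}(ii). Now \eqref{eq:steps} gives the claim for $\alpha_j^+$ modulo $\mfm^{k+1}$.
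\end{proof}

By Proposition \ref{prop:rec}(iv), we always have $\ord_{v_j}\alpha_j^+\geq0$ and $\ord_{v_j}\beta_j\geq0$. For an object with index $j$, we use a bar to denote its part in the degrees that vanish on $v_j$. For a $v_j$-regular automorphism, this means taking that part of the logarithm. If $g$ is $v_j$-regular and $\ord_{v_j}\varphi\geq0$, then $\overline{g\varphi}=\bar g\bar\varphi$.

\begin{lemma}\label{lemma:F}
There is a $v_1$-regular automorphism $g$ such that $F=\bar g\,\bar\alpha_1^+$.
\end{lemma}
\begin{proof}
The class $F\in H^1(U,L)[[t]]$ is represented by $\alpha_{\tau_+\tau_-}=\alpha_{\tau_+}-\alpha_{\tau_-}$. A section $\chi^m$ of $L$ over $U_{\tau'}$ extends to $U_{\tau_\pm}$ exactly when $\pm m(\nu)\geq1$. So $F$ is the part of $\alpha_{\tau_+}-\alpha_{\tau_-}$ with $m(v_1)=0$.

By Lemma \ref{lemma:vertical}(v), Lemma \ref{lemma:escape} applies to the half-line going down from $-\nu$. Thus $\ord_{-v_1}\alpha_{\tau_-}>0$, and $\alpha_{\tau_-}$ does not contribute. By Lemma \ref{lemma:vertical}(iii) and (iv), the segment from $\nu$ to $p_1^+(v_1)$ is clear and has $\psi<0$. The claim follows from Lemma \ref{lemma:transport} and \eqref{eq:split}, with $g=g_{\tau_+\sigma_1^+}$.
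\end{proof}

\subsection{Leading terms}
\begin{prop}\label{prop:halt}
Suppose that $\TM$ halts. Then $F_1\neq0$, and there is a non-zero $a\in\mfm$ such that $a^2$ divides $F_1,\ldots,F_b$.
\end{prop}
\begin{proof}
We first describe the effect of crossing one wall. Fix $j$ and put $q=\chi^{-u_j}$. Let $\Gamma_j\subset M_0$ be the sublattice vanishing on $v_j$ and $n_j$. A character with $m(v_j)=0$ and $m(n_j)=l\geq0$ can be written as $\chi^{m+lu_j}q^l$, with $m+lu_j\in\Gamma_j$. So $\bar\alpha_j^+$ lies in $R_j=\KK[\Gamma_j][q][[t]]$.

Consider a linear form that vanishes at $v_j$. If it is non-negative near $v_j$ on the hyperplane $u_j=0$, it is a multiple of $u_j$. If it is non-negative near $v_j$ on the half-space $u_j\leq0$, it is a non-positive multiple. Since $u_j$ is primitive, Lemma \ref{lemma:steps}(ii)--(v) give the following. The derivation $\log\bar G_j$ is a combination of the $q^i\partial(c,0)$ with $i\geq0$. The derivation $\log\bar H_j$ is such a combination plus a multiple of $\partial(j,u_j)$, with coefficient in $\mfm\setminus\mfm^2$. On $R_j$ we have $\partial(j,u_j)=\partial/\partial q$.

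Hence $\bar G_j^{\pm1}$ and $\bar H_j$ preserve $\chi^m\KK[q][[t]]$ for each $m\in\Gamma_j$. Let $\Psi_j$ be the ring homomorphism on $R_j$ that applies $\bar H_j\bar G_j$ and then sets $q=0$. Then $a_j=\Psi_j(q)$ lies in $\mfm\setminus\mfm^2$. For $m\in\Gamma_j$ and $P\in\KK[q][[t]]$ we have
\begin{equation}\label{eq:Psi}
\Psi_j\big(\chi^mP(q)\big)=(\text{a unit of }\KK[[t]])\cdot P(a_j)\,\chi^m.
\end{equation}

Set $\zeta_j=\bar G_j^{-1}\bar\alpha_j^+\in R_j$. By \eqref{eq:steps} and Lemma \ref{lemma:steps}, the characters in $\alpha_j^-$ are non-negative on $v_j$ and $n_j$, and $\bar\alpha_j^-=\bar H_j\bar G_j\zeta_j$. By \eqref{eq:orbit}, those that vanish on $v_{j-1}$ are exactly those in $\Gamma_j$, so their total contribution is $\Psi_j(\zeta_j)$. Therefore
\begin{equation}\label{eq:zeta}
\zeta_{j-1}=\Psi_j(\zeta_j)+\bar G_{j-1}^{-1}\bar\beta_{j-1}\qquad(j\geq2).
\end{equation}

Let $J$ be the unique positive multiple of $r$ with $m_*(v_J)=0$. Then $\zeta_{J+1}=0$ by Proposition \ref{prop:vanish}. By Lemma \ref{lemma:steps}(ii), $\bar\beta_j=0$ for $j\neq J$, and $\bar\beta_J\in\chi^{m_*}\KK[q][[t]]$ with $q=\chi^{-u_J}$. The derivations in $\log\bar G_J$ preserve this last module. So $\zeta_J=\chi^{m_*}P(q)$ for some $P\in\KK[q][[t]]$. If $\alpha=\alpha^{(1)}$, then $P\equiv1$ modulo $\mfm$ by Lemma \ref{lemma:steps}(vi).

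Define $m_J=m_*$, and for $j=J,\ldots,2$ put $l_j=m_j(n_j)$ and $m_{j-1}=m_j+l_ju_j$. By Proposition \ref{prop:rec}(i), (ii) and descending induction, $m_j$ has non-negative coefficients and does not involve $x_{j+1}$, and $l_j$ is its coefficient of $x_j$. Moreover $l_J\geq1$ and $l_{j-1}\geq4l_j$. From \eqref{eq:Psi} and \eqref{eq:zeta} we obtain
\[\zeta_1=(\text{a unit of }\KK[[t]])\cdot P(a_J)\,a_2^{l_2}\cdots a_J^{l_J}\,\chi^{m_1}.\]
This is divisible by $a_2^2$, and it is non-zero for $\alpha=\alpha^{(1)}$. The $a_j$ do not depend on $\alpha$. By Lemma \ref{lemma:F}, $F$ is the image of $\zeta_1$ under the $\KK[[t]]$-linear automorphism $\bar g\bar G_1$. So we may take $a=a_2$.
\end{proof}

\subsection{Proofs of the main results}\label{sec:proofs}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Given $\TM$, construct $Y$, $L$ and $U$ as in \S\ref{sec:fan}, and define $X$ by \eqref{eq:X}. The forms of Proposition \ref{prop:rec} and the constants $\Lambda,\kappa,\Theta$ are fixed once and for all, and every other step is effective. We have $\dim X=43$, and $\dim H^2(X,\T_X)\leq1$ by Proposition \ref{prop:single}. In particular, the hull is defined by at most one equation. Let $R$ be the ring in that proposition.

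Suppose that $\TM$ does not halt. Proposition \ref{prop:vanish} with $j_0=\epsilon=1$ shows that $\bar\alpha_1^+=0$. By Lemma \ref{lemma:F}, all $F_i$ vanish. So $R$ is a power series ring, and $X$ is unobstructed.

Suppose that $\TM$ halts. By Proposition \ref{prop:halt}, the equation $\sum s_iF_i$ is non-zero and divisible by $a^2$, so $R$ is not reduced. The equation also lies in the prime ideal $\langle s_1,\ldots,s_b\rangle$, which does not contain $a$. It therefore has an irreducible factor that does not divide $a$, and $R$ has at least two minimal primes. As $R$ is a power series ring over the hull, the hull has both properties too.

For $n>43$, replace $X$ by $X\times\PP^{n-43}$. By the K\"unneth formula this does not change $H^1$ or $H^2$ of the tangent sheaf, so by \S\ref{sec:prelim} it does not change the hull.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (i) follows from the undecidability of the halting problem. Part (ii) follows from (i), because $X_\Sigma$ is unobstructed exactly when the dimension of its hull equals the computable number $\dim H^1(X_\Sigma,\T_{X_\Sigma})$. The obstruction equations can be computed up to any given degree \cite[\S5.2]{IR}. So a bound as in (iii) would decide unobstructedness.

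For the same reason, every obstructed $X_\Sigma$ is provably obstructed. If ZFC is consistent and proves the unobstructedness of every unobstructed $X_\Sigma$, then searching through all proofs decides unobstructedness. This contradicts (i), and proves (iv).
\end{proof}

\begin{rem}\label{rem:proj}
Suppose that $X_\Sigma$ is smooth and projective, and embed it by a very ample complete linear system $|H|$. Since $H^2(X_\Sigma,\CO)=H^1(X_\Sigma,\CO(H))=0$, the local Hilbert functor is smooth over $\Def_{X_\Sigma}$. Equations over $\QQ$ for the Hilbert scheme can be written down using \cite{gotzmann}. Smoothness at a given rational point can then be decided by comparing the local dimension with the embedding dimension. Thus unobstructedness is decidable for smooth projective toric varieties, and ``complete'' cannot be replaced by ``projective'' in Theorem \ref{thm:main}.
\end{rem}

\end{document}
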